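\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hl}{\hat\lambda}
\newcommand{\hm}{\hat\mu}
\newcommand{\sv}{{\mathsf v}}
\newcommand{\sk}{{\mathsf k}}

\title{Exponential mixing for the Lorentz gas in an external field and for H\'enon flows}
\author{Claude}
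\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a planar periodic Lorentz gas with finite horizon, subject to any sufficiently small smooth stationary force, mixes exponentially in continuous time with respect to its SRB measure. This includes the steady state of the Gaussian thermostat. We prove the same for suspensions of Benedicks--Carleson attractors, for all $C^3$ roof functions outside a closed hyperplane. A suitable choice of inducing scheme takes the place of a contact structure or a smooth stable foliation.
\end{abstract}

\section{Introduction}

Young towers~\cite{Y98} give exponential decay of correlations for many maps that are not uniformly hyperbolic diffeomorphisms. Standard examples are the collision map of a planar dispersing billiard, its perturbations by small external forces~\cite{C01}, and the H\'enon maps of Benedicks and Carleson~\cite{BC91,BY00}.

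Much less is known for the corresponding flows. Dolgopyat's method~\cite{D98} has been extended to flows with a smooth stable foliation~\cite{BV05,AGY06,AM16}, and to contact flows~\cite{L04}. The contact structure underlies the theorem of Baladi, Demers and Liverani~\cite{BDL18} that the finite horizon Lorentz flow with no force mixes exponentially; see~\cite{DL26} for a survey. Tsujii and Zhang~\cite{TZ23} dispensed with both assumptions for $C^\infty$ Anosov flows in dimension three. For forced Lorentz gases and for H\'enon flows, the best rate that we know of is superpolynomial, and it is proved only for a prevalent set of systems~\cite{M07,M18}.

Our approach parallels an idea of Melbourne and Varandas~\cite{MV23}. Even when a Markov model is available, one can build another, with countably many branches and exponential tails, that has the regularity needed for Dolgopyat's argument. They use this freedom to obtain smooth boundaries for Axiom~A attractors with $C^{1+}$ stable holonomies. We use it to control the temporal distance when no smoothness of holonomies is assumed. Informally:
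\begin{quote}
\emph{Consider a three-dimensional flow modelled by a Young tower with exponential tails, either dissipative or nearly conservative. Unless its temporal distance is degenerate, it has another such model in which the temporal distance has a definite size on every cylinder.}
\end{quote}
Theorem~\ref{thm:induce} makes this precise.

To state the main application, let $Q$ be the complement in $\T^2$ of finitely many open convex scatterers with disjoint closures and $C^4$ boundaries of positive curvature. We assume \emph{finite horizon}: every straight line enters a scatterer. A particle at $q\in Q$ with direction $\omega\in S^1$ moves by
\begin{equation}\label{eq:motion}
\dot q=\sv(q,\omega)(\cos\omega,\sin\omega),\qquad \dot\omega=\sv(q,\omega)\,\sk(q,\omega),
\end{equation}
and its direction is reflected at $\partial Q$. Thus $\sv$ is the speed and $\sk$ is the curvature of the path. This is the form taken by the forced billiards of~\cite{C01} on a level set of their integral of motion. For small $\sk$, the collision map has a unique SRB measure~\cite{C01}. Its suspension is the SRB measure $\mu$ of the flow $f_t$.

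\begin{thm}\label{thm:A}
Given $Q$ and $B_0>0$, there is $\eps_0>0$ with the following property. Suppose that $\|\sv\|_{C^3},\|\sk\|_{C^3}\le B_0$ and $\|\sv-1\|_{C^1}+\|\sk\|_{C^1}\le\eps_0$. Then for each $\alpha\in(0,1]$ there are $c,C>0$ such that
\[
\Big|\int v_1\;v_2\circ f_t\,d\mu-\int v_1\,d\mu\int v_2\,d\mu\Big|\le Ce^{-ct}\|v_1\|_{C^\alpha}\|v_2\|_{C^\alpha}
\]
for all $v_1,v_2\in C^\alpha(Q\times S^1)$ and $t\ge0$.
\end{thm}

\begin{rmk}
A constant electric field $E$ with a Gaussian thermostat corresponds to $\sv=1$ and $\sk=E\cdot(-\sin\omega,\cos\omega)$. This is the model for which Chernov, Eyink, Lebowitz and Sinai derived Ohm's law~\cite{CELS93}. For small $E\ne0$ its steady state is singular, and Theorem~\ref{thm:A} shows that velocity correlations in this state decay exponentially. Small potential forces and magnetic fields are also covered. Chernov~\cite{C08} proved that these flows are Bernoulli. We make no genericity assumption on the table or the force. The constants $c,C$ may depend on the force.
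\end{rmk}

\begin{thm}\label{thm:B}
Let $T(x,y)=(1-ax^2+y,bx)$, with $(a,b)$ a Benedicks--Carleson parameter as in~\cite{BY00} and $b$ sufficiently small. Let $D$ be a closed disk containing the attractor in its interior. There is a nonzero continuous linear functional $\mathcal L$ on $C^3(D)$ such that, for every positive $\tau\in C^3(D)$ with $\mathcal L(\tau)\ne0$, the suspension flow with roof $\tau$ mixes exponentially for H\"older observables with respect to its SRB measure.
\end{thm}

\begin{rmk}
The functions $p_w,q_w$ in Section~\ref{sec:induce} are finite-difference versions of the templates of Tsujii~\cite{T18} and Tsujii--Zhang~\cite{TZ23}. The idea of running Dolgopyat's argument at a scale that depends on the point is also from~\cite{TZ23}. Leclerc~\cite{Le25} has used templates on Axiom~A basic sets of surfaces. The difficulties here are that the derivatives of the induced map are unbounded, its domain is a Cantor set, and a single return may skip arbitrarily many scales. Our inducing times are two-sided Pliss times. Related ways of producing towers with exponential tails appear in~\cite{Cl18,BCS25}.
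\end{rmk}

Section~\ref{sec:induce} constructs the inducing scheme. Section~\ref{sec:decay} deduces exponential mixing from it. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:A} and~\ref{sec:B}.

\section{Good inducing for three-dimensional flows}\label{sec:induce}

Let $\cB$ be a countable alphabet and let $\sigma$ be the shift on $\Sigma=\cB^\Z$. We write $z=\eta.\xi$, with \emph{past} $\eta=(z_i)_{i<0}$ and \emph{future} $\xi=(z_i)_{i\ge0}$. Finite words are denoted $h,w,\gamma$. Each letter has a \emph{size} $\ell(\beta)\ge1$, and the size of a word is the sum of the sizes of its letters. Fix $C_0\ge1$ and $\theta\in(0,1)$.

A \emph{Gibbs suspension} is the suspension flow over $\sigma$ given by an invariant probability measure $\nu$ and a roof $\varphi$ such that:
\begin{itemize}
\item[(G1)] The conditional probability $g(\beta\xi)$ that $z_{-1}=\beta$, given the future $\xi$, satisfies $0<g(\beta\xi)\le e^{C\theta^n}g(\beta\xi')$ whenever $\xi,\xi'$ share their first $n\ge0$ letters.
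\item[(G2)] $\int e^{t\ell(z_0)}d\nu<\infty$ for some $t>0$. Also $\inf\varphi>0$, $\varphi(z)\le\ell(z_0)$, and $|\varphi(z)-\varphi(z')|\le C_0\theta^n$ whenever $z_i=z_i'$ for $|i|\le n$.
\end{itemize}

Fix two letters $\beta_0,\beta_1$, and let $\eta_i,\xi_i$ be the past and future consisting only of $\beta_i$. The \emph{temporal distance} on a word $w$ is
\[
\Delta_w(\eta,\xi)=\sum_{j\in\Z}\big\{\varphi\sigma^j(\eta.w\xi)-\varphi\sigma^j(\eta_0.w\xi)-\varphi\sigma^j(\eta.w\xi_0)+\varphi\sigma^j(\eta_0.w\xi_0)\big\}.
\]
By (G2) it is continuous and uniformly bounded. It is additive:
\begin{equation}\label{eq:add}
\begin{aligned}
\Delta_{w\gamma}(\eta,\xi)&=\Delta_w(\eta,\gamma\xi)-\Delta_w(\eta,\gamma\xi_0),\\
\Delta_{hw}(\eta,\xi)&=\Delta_w(\eta h,\xi)-\Delta_w(\eta_0h,\xi).
\end{aligned}
\end{equation}
A \emph{scale function} is a positive function $A$ on words, including the empty word, such that for some $C_1\ge1$, $\theta_1<1$ and some finite set $\mathcal E$ of pairs $(\eta,\xi)$:
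\begin{itemize}
\item[(S1)] $A(hw\gamma)\le C_1\theta_1^{|h|+|\gamma|}A(w)$;
\item[(S2)] $A(w\beta)\ge e^{-C_1\ell(\beta)}A(w)$ for each letter $\beta$;
\item[(S3)] $C_1^{-1}A(w)\le\max_{\mathcal E}|\Delta_w|\le\sup|\Delta_w|\le C_1A(w)$.
\end{itemize}

The next hypotheses say that the suspension comes from a smooth map of a surface.
\begin{itemize}
\item[(H1)] There are $C^1$ arcs $W^u(\eta),W^s(\xi)\subset\R^2$ of length at most $C_0$. They are graphs over the horizontal and vertical axes respectively, with slopes of modulus at most $\theta$, and they meet at a point $\pi(\eta.\xi)$. The distances $|\pi(\eta.\xi_0)-\pi(\eta.\xi_1)|$ and $|\pi(\eta_0.\xi)-\pi(\eta_1.\xi)|$ are at least $C_0^{-1}$.
\item[(H2)] For each letter there are a $C^3$ local diffeomorphism $F_\beta$ and a $C^3$ function $\varphi_\beta$ with $F_\beta(\pi z)=\pi\sigma z$ and $\varphi_\beta(\pi z)=\varphi(z)$ when $z_0=\beta$. They are defined on the balls of radius $e^{-\ell(\beta)}$ about these points $\pi z$. There, their first three derivatives and $(DF_\beta)^{-1}$ are bounded by $e^{\ell(\beta)}$.
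\item[(H3)] $F_\beta$ maps $W^s(\beta\xi)$ into $W^s(\xi)$ with derivative at most $\theta$. It maps a subarc of $W^u(\eta)$, containing all the points $\pi(\eta.\beta\xi)$, onto $W^u(\eta\beta)$ with derivative at least $\theta^{-1}$. For each word there is $\lambda_w>0$ such that the derivative of the composition $F_w$ along the corresponding unstable subarcs is within a factor $C_0$ of $\lambda_w^{-1}$.
\end{itemize}
We also assume that the flow is nearly conservative or dissipative, in the following sense.
\begin{itemize}
\item[(C)] The derivative of $F_w$ along the arcs $W^s(w\xi)$ is within a factor $C_0$ of a number $\mu_w$, and $C_0^{-1}\lambda_w^{1+\delta}\le\mu_w\le C_0\lambda_w^{1-\delta}$ with $\delta=\frac1{100}$. In this case put $\kappa=\frac15$.
\item[(D)] That derivative is at most $C_0\lambda_w^{1+2\kappa}$ for some $\kappa\in(0,\frac15]$. In this case put $\delta=0$.
\end{itemize}

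\begin{thm}\label{thm:induce}
Suppose that a Gibbs suspension satisfies (H1)--(H3), and (C) or (D). Then at least one of the following holds.
\begin{itemize}
\item[(a)] There are $C,a$, depending only on $C_0,\theta,\kappa$, such that
\[
|\Delta_w(\eta,\xi)|\le C(|w|e^K)^a\lambda_w^{1+\kappa}
\]
whenever $w$ is nonempty and $\beta_0,\beta_1$ and all letters of $\eta,w,\xi$ have size at most $K$.
\item[(b)] There is a set of positive measure in $\Sigma$ whose first return map is, mod $0$, the full shift over an alphabet $\cA$ of words in $\cB$. With the induced measure and roof, this shift defines a Gibbs suspension that has a scale function.
\end{itemize}
\end{thm}

The proof occupies the rest of this section. We write $\asymp$ for equality up to bounded factors. The chain rule gives $\lambda_{hw}\asymp\lambda_h\lambda_w$ and $C^{-1}e^{-\ell(w)}\le\lambda_w\le C\theta^{|w|}$. The same holds for $\mu_w$ in case (C).

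\paragraph{Coordinates on a cylinder.}
Let $u(\xi)$ be the arclength coordinate of $\pi(\eta_0.\xi)$ on $W^u(\eta_0)$, and $s(\eta)$ that of $\pi(\eta.\xi_0)$ on $W^s(\xi_0)$. Put
\begin{align*}
\hl_w&=u(w\xi_1)-u(w\xi_0),&X_w(\xi)&=\{u(w\xi)-u(w\xi_0)\}/\hl_w,\\
\hm_w&=s(\eta_1w)-s(\eta_0w),&Y_w(\eta)&=\{s(\eta w)-s(\eta_0w)\}/\hm_w.
\end{align*}
Then $|\hl_w|\asymp\lambda_w$ and $X_w$ is uniformly bounded. In case (C), likewise $|\hm_w|\asymp\mu_w$ and $Y_w$ is uniformly bounded, and we define
\[
c_w=\Delta_w(\eta_1,\xi_1),\quad p_w(\eta)=\Delta_w(\eta,\xi_1)-c_wY_w(\eta),\quad q_w(\xi)=\Delta_w(\eta_1,\xi)-c_wX_w(\xi).
\]
In case (D) we instead set $Y_w=c_w=q_w=0$ and $p_w(\eta)=\Delta_w(\eta,\xi_1)$. In case (C), \eqref{eq:add} gives the exact identities
\begin{equation}\label{eq:c}
c_{w\gamma}=\frac{\hl_{w\gamma}}{\hl_w}c_w+q_w(\gamma\xi_1)-q_w(\gamma\xi_0),\qquad
c_{hw}=\frac{\hm_{hw}}{\hm_w}c_w+p_w(\eta_1h)-p_w(\eta_0h).
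\end{equation}

\paragraph{Tempered sequences.}
Let $\eps>0$ be small and let $K\ge\max_i\ell(\beta_i)$. A word is \emph{$K$-tempered} if its letters have size at most $K$. A past or future is \emph{$K$-tempered} if its $k$th letter from the dot has size at most $K+\eps k$, for all $k\ge1$. For nonempty $w$ put $M=|w|e^K$. We write $O_*(t)$ for a quantity bounded by $CM^at$, where $C,a$ depend only on $C_0,\theta,\kappa$. Finitely many exponents $a$ will occur, and $\eps$ is chosen small in terms of them and of $\theta,\kappa$.

We use the Hadamard--Perron theorem in its usual tempered form (cf.~\cite{KS86}). If the past of $z$ is $K$-tempered, there is a $C^3$ local unstable manifold extending a distance $M^{-a}$ on both sides of $\pi z$. It contains the nearby points of the unstable arc. In arclength, its $k$th backward iterate has first three derivatives $O_*(\theta^{k/2})$, and the logarithm of the speed of this iterate has Lipschitz constant $O_*(1)$. Indeed, use affine charts adapted to the two arcs at $\pi\sigma^{-k}z$, rescaled by $(Ce^{K+\eps k})^{-3}$. In these charts the maps are uniformly $C^3$-close to hyperbolic diagonal maps, so the uniform theorem applies.

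Consequently, the sum $\tau^u$ of the roof functions over all negative times is defined on this manifold up to an additive constant, and its first three derivatives are $O_*(1)$. The same statements hold for tempered futures, stable manifolds, and the sum $\tau^s$ over nonnegative times.

\begin{lemma}\label{lem:exp}
Let $\eta,w,\xi$ be $K$-tempered. Then $\Delta_w(\eta,\xi)=O_*(\lambda_w^{1-\delta})$ and
\begin{equation}\label{eq:exp}
\Delta_w(\eta,\xi)=c_wX_w(\xi)Y_w(\eta)+X_w(\xi)p_w(\eta)+Y_w(\eta)q_w(\xi)+O_*(\lambda_w^{1+\kappa}).
\end{equation}
In case (C), if $\ell(\beta)\le K$, then $X_{\beta w}(\xi)-X_w(\xi)$ and $Y_{w\beta}(\eta)-Y_w(\eta)$ are $O_*(\lambda_w^{1/3})$.
\end{lemma}

\begin{proof}
All the quantities are bounded, so we may assume that $\lambda_w$ is less than any fixed power of $M^{-1}$. Write $\lambda_{i,j}$ for $\lambda$ of the subword of $w$ in positions $[i,j)$. Let $m$ be least with $\lambda_{0,m}\le\lambda_w^{1/2}$. Then $\lambda_{0,m}$ and $\lambda_{m,|w|}$ are within a factor $CM$ of $\lambda_w^{1/2}$. Put $r=\lambda_w^{(1-\delta)/2}$. The points $Z(\eta,\xi)=\pi\sigma^m(\eta.w\xi)$ lie within $O_*(r)$ of $Z(\eta_0,\xi_0)$.

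\emph{Step 1: comparison of leaves.}
Use affine charts adapted to the arcs along the orbit of $\eta_0.w\xi_0$. Take boxes of size $\asymp\rho=M^{-a}$ with $a$ large. On these boxes the derivative of the $j$th map $F_j$ differs by at most $M^{-4}$ from a diagonal matrix. Since $|w|\le M$, products of expansion or contraction factors in the boxes are comparable to those along the reference orbit.

Let $j_0$ be least with $\lambda_{0,j_0}\le\rho^2$. Then $j_0<m$ and $\lambda_{j_0,m}^{1-\delta}=O_*(r)$. At time $j_0$, the local unstable manifolds for $\eta.w\xi_0$ and $\eta_0.w\xi_0$ cross the box as graphs of bounded slope. They continue to do so up to time $m$.

Take points $P_m,P_m'$ on the two graphs with the same first coordinate, and tangent vectors $v_m,v_m'$ there with first component $1$. Pull them back to times $j_0\le j\le m$. The vectors $P_j-P_j'$ stay in the vertical cone, so
\[
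|P_j-P_j'|\le C\lambda_{j_0,j}^{1-\delta},\qquad |v_j|,|v_j'|\le C\lambda_{j,m}.
\]
Hence $d_j=v_j-v_j'$ satisfies $d_{j+1}=DF_j(P_j)d_j+O_*(r)$. Moreover $d_{j_0}=O_*(r)$, and the first component of $d_m$ vanishes. Solving backwards for the first components and forwards for the second gives $\max|d_j|\le CM^{-4}\max|d_j|+O_*(r)$. Shrinking the boxes by a constant factor if necessary, we obtain $\max|d_j|=O_*(r)$.

The derivative of $\tau^u$ along $v_m$ is $\sum_{j<m}D\varphi_j(P_j)v_j$, where $\varphi_j$ is the roof function used at time $j$. For each graph the terms with $j<j_0$ total $O_*(r)$. The remaining terms for the two graphs differ in total by $O_*(r)$.

Thus the two graphs, and the functions $\tau^u$ on them, have first derivatives differing by $O_*(r)$ on an interval of length $\rho$. Their third derivatives are $O_*(1)$. By interpolation, their second derivatives differ by $O_*(r^{1/2})$. Reversing time gives the same conclusions for stable manifolds and $\tau^s$.

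\emph{Step 2: Taylor expansion.}
At time $m$, straighten the reference manifolds to the coordinate axes. The other manifolds are graphs $y=U_\eta(x)$ and $x=S_\xi(y)$, with first derivatives $O_*(r)$ and second derivatives $O_*(r^{1/2})$. Normalise the functions $\tau^u_\eta(x)$ and $\tau^s_\xi(y)$ to vanish at $0$. Write $Z(\eta,\xi)=(x,y)$, $x_\xi=S_\xi(0)$ and $y_\eta=U_\eta(0)$. Splitting the series for $\Delta_w$ at time $m$ gives
\[
\Delta_w(\eta,\xi)=\tau^u_\eta(x)-\tau^u_{\eta_0}(x_\xi)+\tau^s_\xi(y)-\tau^s_{\xi_0}(y_\eta).
\]
Also $x=x_\xi+S_\xi'(0)y_\eta+O_*(r^{5/2})$ and $y=y_\eta+U_\eta'(0)x_\xi+O_*(r^{5/2})$. By Step 1,
\begin{equation}\label{eq:two}
\Delta_w(\eta,\xi)=\tilde p(\eta)x_\xi+\tilde q(\xi)y_\eta+O_*(r^{5/2}),
\end{equation}
where $\tilde p(\eta)=(\tau^u_\eta-\tau^u_{\eta_0})'(0)+(\tau^s_{\xi_0})'(0)U_\eta'(0)=O_*(r)$, and symmetrically $\tilde q(\xi)=O_*(r)$. In particular $\Delta_w=O_*(r^2)$.

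The distortion bound along local unstable manifolds gives $x_\xi/x_{\xi_1}=X_w(\xi)+O_*(r)$. In case (C) we likewise have $y_\eta/y_{\eta_1}=Y_w(\eta)+O_*(r)$. In case (D) we have $\tilde q(\xi)y_\eta=O_*(\lambda_w^{1+\kappa})$. Since $r^{5/2}\le\lambda_w^{6/5}$, equation~\eqref{eq:two} becomes
\[
\Delta_w(\eta,\xi)=x_{\xi_1}\tilde p(\eta)X_w(\xi)+y_{\eta_1}\tilde q(\xi)Y_w(\eta)+O_*(\lambda_w^{1+\kappa})
\]
in both cases. Substituting $\xi_1$ and $\eta_1$ identifies the coefficients and yields~\eqref{eq:exp}.

Finally, take $\eta=\eta_0\beta$. By the distortion bound, $X_{\beta w}(\xi)$ is within $O_*(r)$ of the ratio of the first coordinates of $Z(\eta,\xi)$ and $Z(\eta,\xi_1)$. These are $x_\xi+O_*(r^2)$ and $x_{\xi_1}+O_*(r^2)$. In case (C), both $|x_{\xi_1}|^{-1}$ and $|y_{\eta_1}|^{-1}$ are $O_*(\lambda_w^{-(1+\delta)/2})$. This proves the last assertion for $X$, and the argument for $Y$ is symmetric.
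\end{proof}

\begin{lemma}\label{lem:limit}
Let $\eta,w,\xi$ be $K$-tempered. If $\gamma$ is an initial segment of $\xi$, then
\begin{equation}\label{eq:plim}
p_{w\gamma}(\eta)/\hl_{w\gamma}-p_w(\eta)/\hl_w=O_*(\lambda_w^\kappa).
\end{equation}
In case (C), if $h$ is a final segment of $\eta$, then
\begin{equation}\label{eq:qlim}
q_{hw}(\xi)/\hm_{hw}-q_w(\xi)/\hm_w=O_*(\lambda_w^{1+\kappa}/\mu_w).
\end{equation}
\end{lemma}

\begin{proof}
First append one letter $\beta$ of size at most $K$. We have
\[
p_{w\beta}(\eta)=\Delta_{w\beta}(\eta,\xi_1)-Y_{w\beta}(\eta)\Delta_{w\beta}(\eta_1,\xi_1).
\]
By Lemma~\ref{lem:exp}, replacing $Y_{w\beta}$ by $Y_w$ costs $O_*(\lambda_w^{4/3-\delta})$. The same lemma gives
\[
\Delta_w(\eta,\beta\xi_i)-Y_w(\eta)\Delta_w(\eta_1,\beta\xi_i)=X_w(\beta\xi_i)p_w(\eta)+O_*(\lambda_w^{1+\kappa}),\qquad i=0,1.
\]
Subtract these equations and use~\eqref{eq:add}. Since $X_w(\beta\xi_1)-X_w(\beta\xi_0)=\hl_{w\beta}/\hl_w$ and $\lambda_w/\lambda_{w\beta}=O_*(1)$, this proves~\eqref{eq:plim} for one letter.

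Now append the letters of $\gamma$ in turn. The $k$th error is at most $(k+1)^ae^{a\eps k}\theta^{\kappa k}O_*(\lambda_w^\kappa)$, which is summable for small $\eps$. The proof of~\eqref{eq:qlim} is symmetric, because $\lambda_h^{1+\kappa}/\mu_h\le C\theta^{(\kappa-\delta)|h|}$.
\end{proof}

\paragraph{Three obstructions to alternative (a).}
By Lemma~\ref{lem:limit}, the limits
\begin{equation}\label{eq:obs}
\lim_{k\to\infty}p_{w\beta_0^k}(\eta_0h)/\hl_{w\beta_0^k},\qquad
\lim_{k\to\infty}q_{\beta_0^kw}(\gamma\xi_0)/\hm_{\beta_0^kw}
\end{equation}
exist for all words $h,w,\gamma$. Put $\iota_p=0$ if all limits of the first kind vanish, and $\iota_p=1$ otherwise. Define $\iota_q$ from the second kind; in case (D), $\iota_q=0$. Lemma~\ref{lem:limit} and continuity in $\eta,\xi$ show that, for tempered data,
\begin{equation}\label{eq:triv}
p_w(\eta)=O_*(\lambda_w^{1+\kappa})\ \text{ if }\iota_p=0,\qquad
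q_w(\xi)=O_*(\lambda_w^{1+\kappa})\ \text{ if }\iota_q=0.
\end{equation}

Suppose that $\iota_p=\iota_q=0$. By~\eqref{eq:c} and~\eqref{eq:triv}, estimate~\eqref{eq:plim} holds for one letter with $c$ in place of $p$. The same summation extends it to all $\gamma$. So there is a third family of limits,
\begin{equation}\label{eq:obs3}
\lim_{k\to\infty}c_{w\beta_0^k}/\hl_{w\beta_0^k}.
\end{equation}
If these also vanish, then $c_w=O_*(\lambda_w^{1+\kappa})$, and~\eqref{eq:exp} gives alternative (a).

We may therefore fix a nonzero limit of each kind in~\eqref{eq:obs} for which one exists, or a nonzero limit~\eqref{eq:obs3} if $\iota_p=\iota_q=0$. These choices involve finitely many letters. We now prove (b).

\paragraph{Construction of the inducing set.}
Let $N$ exceed the sizes of these letters and of $\beta_0,\beta_1$. Put $G(\beta)=\max\{\ell(\beta)-N,0\}$. By (G1) and (G2), there is $t>0$ such that for all large $N$,
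\begin{equation}\label{eq:mgf}
\sup_\xi\sum_\beta g(\beta\xi)e^{tG(\beta)}\le e^{t\eps/20},\quad\text{and so}\quad
\int e^{t\sum_{0\le i<k}G(z_i)}d\nu\le e^{t\eps k/20}.
\end{equation}
Fix such an $N$. From now on constants may depend on all these choices.

Call $m$ a \emph{good time} for $z$ if the sums of $G(z_i)$ over $[m,m+k)$ and over $[m-k,m)$ are each at most $\eps k$, for all $k\ge1$. Let $\Sigma'$ be the set where $0$ is good. Call a word \emph{balanced} if the average of $G$ over each initial and each final segment is at most $\eps$. Let $\cA$ consist of the nonempty balanced words that are not concatenations of two such words.

The word between two good times is balanced. Conversely, in a bi-infinite concatenation of balanced words every junction is good. A time inside one of these words is good exactly when it divides the word into two balanced words. Hence the first return map to $\Sigma'$ is the full shift on $\cA^\Z$.

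\begin{lemma}\label{lem:tail}
The probability that $[0,n]$ contains no good time decays exponentially.
\end{lemma}

\begin{proof}
On this event each integer in $[0,n]$ is an endpoint of an interval on which the average of $G$ exceeds $\eps$. By~\eqref{eq:mgf}, the probability that one of these intervals is longer than $n$ is exponentially small. Otherwise they all lie in $[-n,2n]$, and their union has length at least $n/2$. Choose a subfamily with the same union and multiplicity at most two. Then $\sum_{-n\le i<2n}G(z_i)\ge\eps n/4$. By~\eqref{eq:mgf}, this has probability at most $e^{-t\eps n/10}$.
\end{proof}

Thus $\nu(\Sigma')>0$ and the return time has exponential tails. Since $\ell(w)\le(N+\eps)|w|$ for balanced $w$, the sizes of the new letters have an exponential moment. The regularity in (G2) for the induced roof follows by summing two geometric series.

For (G1), let $\nu_\xi$ be the conditional law of the past. Then $\nu_\xi\le e^{C\theta^n}\nu_{\xi'}$ when $\xi,\xi'$ share $n$ letters. Write $\Sigma'=\Sigma'_-\times\Sigma'_+$. The new conditional probabilities are $\nu_\xi(\Sigma'_-w)/\nu_\xi(\Sigma'_-)$ for $w\in\cA$, so they satisfy (G1).

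Each letter of size at most $N$ belongs to $\cA$. So the reference sequences are still available, and inducing does not change the temporal distance.

\paragraph{The scale function.}
Consider now only words, pasts and futures built from $\cA$. Such pasts and futures are $N$-tempered, and such a word with $n$ original letters is $(N+\eps n)$-tempered. Hence $O_*(\lambda_w^{1+\kappa})=O(\lambda_w^{1+\kappa/2})$ for small $\eps$. Applying Lemma~\ref{lem:limit} to the first or last original letter of $w$ shows that $p_w/\hl_w$ and $q_w/\hm_w$ are bounded. With~\eqref{eq:triv}, this gives
\begin{equation}\label{eq:pq}
|p_w|\le C(\iota_p\lambda_w+\lambda_w^{1+\kappa/2}),\qquad
|q_w|\le C(\iota_q\mu_w+\lambda_w^{1+\kappa/2}).
\end{equation}
Terms with $\iota_q$ are omitted in case (D). Define
\[
A(w)=|c_w|+\iota_p\lambda_w+\iota_q\mu_w+\lambda_w^{1+\kappa/2}.
\]

In (S1) and (S2) only $c_w$ needs attention. Let $\gamma$ have $k$ new letters. Iterating~\eqref{eq:c} one new letter at a time and using~\eqref{eq:pq}, we obtain
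\[
|c_{w\gamma}|\le C\theta^k|c_w|+C\sum_{i=1}^k\theta^{k-i}\theta^{i-1}A(w)\le C(k+1)\theta^kA(w).
\]
Extension on the left is symmetric, so (S1) holds. Solving the first identity in~\eqref{eq:c} for $c_w$ gives $|c_w|\le Ce^{3\ell(\gamma)}A(w\gamma)$, so (S2) holds.

The upper bound in (S3) follows from~\eqref{eq:exp} and~\eqref{eq:pq}. For the lower bound, put $(\eta_1,\xi_1)$ in $\mathcal E$, so that $\max_{\mathcal E}|\Delta_w|\ge|c_w|$.

Suppose that $\iota_p=1$, and that the chosen nonzero limit has past $\eta_*$ and word $w'$. Take $w_*=w'\beta_0^k$ with $k$ large. Applying~\eqref{eq:plim} to $w_*$ with $K=N$ gives $|p_{w_*w}(\eta_*)|\ge c\lambda_w$ for every balanced $w$. By~\eqref{eq:add}, the left side involves only $\Delta_w(\eta w_*,\xi_1)$ for $\eta\in\{\eta_*,\eta_0,\eta_1\}$, linearly and with bounded coefficients. After adding these three pairs to $\mathcal E$, we have $\max_{\mathcal E}|\Delta_w|\ge c\lambda_w$.

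If $\iota_q=1$, the symmetric argument gives $\max_{\mathcal E}|\Delta_w|\ge c\mu_w$. If $\iota_p=\iota_q=0$, the same argument with~\eqref{eq:obs3} gives $\max_{\mathcal E}|\Delta_w|\ge c\lambda_w$. Each of these bounds also dominates a multiple of $\lambda_w^{1+\kappa/2}$. This proves (S3), and with it Theorem~\ref{thm:induce}.\qed

\section{Exponential decay of correlations for suspension flows}\label{sec:decay}

An \emph{admissible observable} for a Gibbs suspension is a bounded function $v(z,u)$, extended by zero outside $0\le u<\varphi(z)$, such that
\begin{equation}\label{eq:adm}
\int_\R|v(z,u+s)-v(z',u)|\,du\le C_v\,\ell(z_0)(\theta^n+|s|)^\alpha
\end{equation}
whenever $z_i=z_i'$ for $|i|\le n$. Here $\alpha\in(0,1]$ is fixed. We put $\|v\|=|v|_\infty+C_v$ with $C_v$ least.

\begin{thm}\label{thm:decay}
If a Gibbs suspension has a scale function, then the correlations of admissible observables are bounded by $Ce^{-ct}\|v_1\|\|v_2\|$ for some $c,C>0$.
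\end{thm}

\begin{cor}\label{cor:decay}
In the setting of Theorem~\ref{thm:induce}, the same conclusion holds unless alternative (a) does.
\end{cor}

\begin{proof}
The induced suspension is isomorphic to the original one. If two sequences share their new letters in $[-n,n]$, then the corresponding partial sums of $\varphi$ within the zeroth new letter differ by $O(\theta^n)$. Summing~\eqref{eq:adm} over that letter shows that admissible observables remain admissible.
\end{proof}

We turn to the proof of Theorem~\ref{thm:decay}, which does not use (H1)--(H3). Increase $\theta<1$ so that it dominates $\theta_1$ and the finitely many H\"older rates that occur below. Let $\|\cdot\|_\theta$ be the Lipschitz norm for functions of the future, in the metric $\theta^n$ where $n$ is the length of the common initial word.

\paragraph{A one-sided roof.}
By Sinai's lemma, $\varphi=\psi+\chi\circ\sigma-\chi$, where $\chi$ is bounded and H\"older and $\psi$ depends only on the future. Write $\psi_n=\sum_{j<n}\psi\circ\sigma^j$. The function $\chi'(\xi)=\lim_n\{\psi_n(\beta_0^n\xi)-\psi_n(\xi_0)\}$ is bounded and H\"older. Replacing $\psi$ by $\psi+\chi'-\chi'\circ\sigma$, we may assume that this limit vanishes. Coboundaries do not affect $\Delta$, so
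\begin{equation}\label{eq:gauge}
\psi_{|h|}(hw\xi)-\psi_{|h|}(hw\xi_0)=\Delta_w(\eta_0h,\xi).
\end{equation}
Define $Pv(x)=\sum_\beta g(\beta x)v(\beta x)$ and $P_sv=P(e^{-s\psi}v)$.

\begin{lemma}\label{lem:uni}
For each sufficiently large $L$ there is a finite set $\cW$ of words of length $L$ with the following property. For every $w$ there are $h,h',\gamma,\gamma'\in\cW$ such that
\[
(2C_1)^{-1}A(w)\le|\psi_L(hx)-\psi_L(hx')-\psi_L(h'x)+\psi_L(h'x')|\le2C_1A(w)
\]
for all $x\in[w\gamma]$ and $x'\in[w\gamma']$.
\end{lemma}

\begin{proof}
Choose $(\eta,\xi)\in\mathcal E$ maximising $|\Delta_w|$. Let $h$ be the last $L$ letters of $\eta$, let $\gamma$ be the first $L$ letters of $\xi$, and let $h'=\gamma'=\beta_0^L$. By~\eqref{eq:gauge} and~\eqref{eq:add}, the expression in the lemma differs from $\Delta_w(\eta,\xi)$ by a bounded number of values of $\Delta_{hw}$, $\Delta_{w\gamma}$ and $\Delta_{w\gamma'}$. These are $O(\theta^LA(w))$.
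\end{proof}

\paragraph{Critical words and the cone.}
Let $b\in\R$ with $|b|$ large. The \emph{critical word} of a future $x$ is its shortest initial word $w$ with $|b|A(w)\le(4C_1)^{-1}$. It is nonempty, and by (S1) it has length at most $n_b=C\log|b|$. Call it \emph{regular} if its last letter has size at most a large constant $R$. In that case (S2) gives
\begin{equation}\label{eq:reg}
|b|A(w)\ge(4C_1)^{-1}e^{-C_1R}.
\end{equation}

If $w$ is the longest common initial word of $x$ and $x'$, put $d(x,x')=|b|A(w)+\theta^{|w|}$. Following~\cite{D98}, let $\cC_b$ consist of the pairs $(u,v)$ of bounded functions such that $u>0$, $|v|\le u$, and
\[
u(x)\le e^{Bd(x,x')}u(x'),\qquad |v(x)-v(x')|\le Bd(x,x')u(x')\qquad\text{when }d(x,x')\le2.
\]

\begin{lemma}[Cancellation]\label{lem:cancel}
There are $B,C_2\ge1$ such that, for every large $R$ and $L=\lceil C_2R\rceil$, there is $\eps_1\in(0,\frac12)$ with the following property. For all large $|b|$ and $(u,v)\in\cC_b$, one can select a cylinder $[w\gamma]$, $\gamma\in\cW$, for each regular critical word $w$, so that their union $J$ satisfies
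\[
\Big(\{(1-\eps_11_J)P^L(u^2)\}^{1/2},\;P_{ib}^Lv\Big)\in\cC_b.
\]
\end{lemma}

\begin{proof}
Put $U=(P^Lu^2)^{1/2}$ and $V=P_{ib}^Lv$. Let $g_h(x)$ be the weight of the branch $h$ in $P^L$. For $d=d(x,x')\le2$ and $|h|=L$ we have
\[
d(hx,hx')\le C_1\theta^Ld,\qquad g_h(x)\le e^{Cd}g_h(x'),\qquad |b||\psi_L(hx)-\psi_L(hx')|\le2C_1d.
\]
If $BC_1\theta^L\le1$, it follows that $U(x)\le e^{C'd}U(x')$ and $|V(x)-V(x')|\le C'dU(x')$, with $C'$ independent of $B$ and $L$.

If $x\in J$ and $x'\notin J$, their common initial word is an initial segment of a selected word $w\gamma$. By (S1), (S2) and~\eqref{eq:reg}, $d(x,x')\ge c(R)>0$. So both regularity conditions hold for the new pair if $B=2C'+2$ and $\eps_1\le c(R)$.

It remains to arrange that $|V|^2\le(1-\eps_1)U^2$ on $J$. Let $w$ be regular, with $h,h',\gamma,\gamma'$ from Lemma~\ref{lem:uni}. Suppose that the inequality fails at some $x\in[w\gamma]$ and at some $x'\in[w\gamma']$. We use the identity
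\[
U(x)^2-|V(x)|^2=\sum_{|k|=L}g_k(x)\Big\{u(kx)^2-|v(kx)|^2+\big|e^{-ib\psi_L(kx)}v(kx)-V(x)\big|^2\Big\}.
\]
The weights of $h$ and $h'$ are bounded below in terms of $L$. Hence, for small $\eps_1$ and $k\in\{h,h'\}$, we have $|v(kx)|\ge\frac12u(kx)$, and the argument of $e^{-ib\psi_L(kx)}v(kx)$ is within $O_L(\eps_1^{1/2})$ of that of $V(x)$. The same holds at $x'$.

Since $d(x,x')\le2$, the cone condition shows that the arguments of $v(kx)$ and $v(kx')$ differ by $O(\theta^L)$. Thus $|b|$ times the expression in Lemma~\ref{lem:uni} is within $O(\theta^L)+O_L(\eps_1^{1/2})$ of $2\pi\Z$. But it lies between $(8C_1^2)^{-1}e^{-C_1R}$ and $\frac12$. This is a contradiction if $C_2$ is large and $\eps_1$ is small. So one of the two cylinders can be selected.
\end{proof}

Lemma~\ref{lem:cancel} gives no gain on irregular critical words. The next proof shows that they occupy few of the steps along a typical orbit.

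\begin{lemma}[$L^2$ contraction]\label{lem:L2}
There are $c,C>0$ such that $\|P_{ib}^nv\|_{L^2}\le C|b|^Ce^{-cn}\|v\|_\theta$ for all $n\ge0$ and all large $|b|$.
\end{lemma}

\begin{proof}
Since $P_{ib}$ does not increase $L^2$ norms, we may assume that $n=mL\ge n_b$ and $\|v\|_\theta\le1$. Iterating Lemma~\ref{lem:cancel} from $(1,v)$ gives sets $J_1,\dots,J_m$ with
\begin{equation}\label{eq:prod}
\|P_{ib}^{mL}v\|_{L^2}^2\le\int\prod_{k=1}^m(1-\eps_11_{J_k}\circ\sigma^{kL})\,d\nu.
\end{equation}

Let $e(j)$ be the position in $x$ at which the critical word of $\sigma^jx$ ends. If $j<j'$ and $e(j)=e(j')=i$, then (S1) and (S2) give
\[
1<4C_1|b|A(x_j\cdots x_{i-1})\le C_1\theta^{j'-j}e^{C_1\ell(x_i)}.
\]
So at most $C_3\ell(x_i)$ values of $j$ have $e(j)=i$, with $C_3$ independent of $R$. The number of $k\le m$ for which $\sigma^{kL}x$ has an irregular critical word is therefore at most
\[
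C_3\sum_{0\le i<2mL}\ell(x_i)1_{\{\ell(x_i)>R\}}.
\]
Choose $t>0$ with $\int e^{2t\ell}d\nu<\infty$. By (G1), the probability that this number exceeds $m/2$ is at most $e^{-tm/(2C_3)}(1+Ce^{-tR})^{2mL}$. Since $L=\lceil C_2R\rceil$, we can fix $R$ so that this is exponentially small in $m$.

Mark a position $i$ if it ends a regular critical word of $\sigma^{kL}x$ for some $1\le k\le m$. This depends only on $x_0,\dots,x_i$. Reading from the left, select marked positions at least $L$ apart, each as early as possible. Outside the exceptional event just estimated, at least $m/(2C_3RL)$ positions are selected, and they correspond to distinct $k$.

Given the letters up to a selected position, (G1) shows that the next $L$ letters put $\sigma^{kL}x$ in $J_k$ with probability at least some $p>0$. Successive conditioning bounds the contribution of the nonexceptional set to~\eqref{eq:prod} by $(1-\eps_1p)^{m/(2C_3RL)}$.
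\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
We use the Laplace transform, as in~\cite{D98,AGY06}. By (G1) and (G2), $P_s$ is a bounded analytic family on Lipschitz functions in a strip about the imaginary axis.

Let $\|V\|_\theta\le1$ and $\|W\|_{L^2}\le1$. In that strip, the analytic function $\int W\,P_s^nV\,d\nu$ is bounded by $C^n$. On the axis it satisfies Lemma~\ref{lem:L2}. The two-constants theorem, applied on half-disks of fixed radius, bounds it by $C|s|^Ce^{-cn/2}$ for $|\Re s|\le\sigma_0$ and large $|s|$, where $\sigma_0>0$ is fixed.

For real $b$, the operator $P_{ib}$ has essential spectral radius less than $1$, by the usual Lasota--Yorke inequality~\cite{AD01}. If $P_{ib}v=v\ne0$, then $|v|$ is constant and $v\circ\sigma=e^{-ib\psi}v$. Then $P_{ikb}v^k=v^k$ for all $k$, so $b=0$ by Lemma~\ref{lem:L2}. The eigenvalue $1$ of $P_0$ is simple, and its derivative in $s$ is $-\int\varphi\,d\nu\ne0$.

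After shrinking $\sigma_0$, it follows that $\sum_n\int W\,P_s^nV\,d\nu$ extends meromorphically to $|\Re s|\le\sigma_0$, with polynomial growth. Its only possible pole is simple, at $0$, with residue proportional to $\int V\,d\nu\int W\,d\nu$.

Now let $\|v_1\|,\|v_2\|\le1$, let $v_1$ have mean zero, and let $\varrho(t)$, $t\ge0$, be the correlation function. Up to normalisation and a bounded analytic term, its Laplace transform is $\sum_{n\ge1}\int e^{-s\psi_n}V_s\;W_s\circ\sigma^n\,d\nu$, where
\[
V_s(z)=e^{s\chi(z)}\int e^{su}v_1(z,u)\,du,\qquad W_s(z)=e^{-s\chi(z)}\int e^{-su}v_2(z,u)\,du.
\]
Let $V_s^+$ be the conditional expectation of $V_s$ given the future. By (G1), (G2) and~\eqref{eq:adm}, $\|P_sV_s^+\|_\theta\le C(1+|s|)$. By successively replacing the remote past with $\eta_0$, write $W_s=\sum_{k\ge0}W_{s,k}$, where $W_{s,k}$ depends only on $(z_i)_{i\ge-k}$ and $|W_{s,k}|\le C(1+|s|)e^{2\sigma_0\ell(z_0)}\theta^k$. For $n>k$,
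\[
\int e^{-s\psi_n}V_s\;W_{s,k}\circ\sigma^n\,d\nu=\int\big(e^{-s\psi_k}W_{s,k}\circ\sigma^k\big)\,P_s^{n-k}V_s^+\,d\nu.
\]
For small $\sigma_0$, the bracket has $L^2$ norm at most $C(1+|s|)\theta^{k/2}$. Each term with $n\le k$ satisfies the same bound, by H\"older's inequality. Hence the Laplace transform extends to $|\Re s|\le\sigma_0$ with polynomial growth. It has no pole, since $\int V_0\,d\nu=0$.

Convolve $\varrho$ with a smooth bump of width $\epsilon$. Shifting the contour bounds the result by $C\epsilon^{-C}e^{-\sigma_0t}$. By~\eqref{eq:adm}, the convolution differs from $\varrho$ by $O(\epsilon^\alpha)$ for $t\ge1$. Taking $\epsilon=e^{-ct}$ with $c$ small completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

We rule out alternative (a) by comparing the temporal distance with area. This requires a tower whose constants are uniform in the force, so we construct one. In this section, constants depend only on $Q$ and $B_0$ unless stated otherwise.

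Let $T$ be the collision map on $\cM=\partial Q\times[-\frac\pi2,\frac\pi2]$, with the usual coordinates $(r,\vartheta)$, and let $\tau$ be the flight time. The map $T$ depends only on $\sk$. We use the following facts for small forces from Chernov~\cite{C01,C08}. See~\cite{CM06} for the unforced case and the terminology.
\begin{itemize}
\item[(B1)] The singularity set $\partial\cM\cup T^{-1}\partial\cM$ consists of boundedly many horizontal or decreasing curves.
\item[(B2)] $T$ maps nondecreasing curves to unstable curves, with slopes in $[C^{-1},C]$. It expands unstable vectors at $x$ by a factor $\asymp1/\cos\vartheta(Tx)$, and $T^n$ expands them by at least $C^{-1}\theta^{-n}$. The same holds for $T^{-1}$ and nonincreasing curves. These are estimates on individual flights of bounded length, so they remain valid if intervening scatterers are ignored.
\item[(B3)] The SRB measure $m$ of $T$ is ergodic. It is represented by a standard family, that is, a mixture of unstable curves $W$ carrying regular probability densities. For a standard family $\cG$, not necessarily of mass one, let $\cZ(\cG)$ be the integral of $|W|^{-1}$. Then $T^n\cG$ is a standard family, $\cZ(T^n\cG)\le C\{\theta^n\cZ(\cG)+\operatorname{mass}\cG\}$, and $\cZ(m)\le C$.
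\end{itemize}
By the implicit function theorem, $T$ and $\tau$ are $C^3$ off the singularities. Their first three derivatives and $(DT)^{-1}$ are bounded by $C\{\cos\vartheta(x)\cos\vartheta(Tx)\}^{-C}$. By Liouville's formula, the Jacobian of $T$ with respect to $\cos\vartheta\,dr\,d\vartheta$ is $e^{O(\eps_0)}$.

\paragraph{Itineraries.}
Divide $\cM$ by a fixed fine rectangular grid. The \emph{label} of a point records its grid cell and the lift of the next scatterer relative to the current one. Let $\cS$ be the union of the grid lines and the singularity set, and put $\rho(x)=\operatorname{dist}(x,\cS)$. An unstable curve meets $\{\rho<t\}$ within boundedly many intervals of length $O(t)$, so $m(\rho<t)\le Ct$. We consider only points whose full orbits avoid $\cS$.

\begin{lemma}\label{lem:cyl}
Two points whose orbits have the same labels at times $[-n,n]$ are within $C\theta^n$ of each other.
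\end{lemma}

\begin{proof}
Reversing time if necessary, suppose that the segment joining them is nondecreasing. The trajectories issued from it form a thin divergent family. The two extreme ones enter the same convex scatterer. Ignoring other scatterers, so do all those in between, and they enter transversally because $\sk$ is small. Their collision points form a short unstable curve. Its endpoints have the same label, so it lies in one grid cell, and the argument can be repeated $n$ times. The last curve has bounded length, so (B2) gives the result.
\end{proof}

Fix a small $\zeta>0$. The \emph{depth} $D(x)$ is the least $n\ge0$ such that $\rho(y)\ge e^{-\zeta n}$ for every $y$ having the same labels as $x$ on $[-n,n]$. Whether $D(x)=n$ is decided by these labels. By Lemma~\ref{lem:cyl}, $\rho(x)\le Ce^{-\zeta D(x)}$, so $m(D>n)\le Ce^{-\zeta n}$. Fix $N$ large and put
\[
\Lambda=\{x:D(T^kx)\le N+|k|\text{ for all }k\in\Z\}.
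\]
Then $m(\Lambda)\ge\frac12$, and $\rho(T^kx)\ge e^{-\zeta(N+|k|)}$ for $x\in\Lambda$.

\begin{lemma}\label{lem:gap}
The measure of the set of orbits that avoid $\Lambda$ at times $0,\dots,n$ decays exponentially.
\end{lemma}

\begin{proof}
Discard the orbits with $D(T^kx)>\max\{n,\operatorname{dist}(k,[0,n])\}$ for some $k$. They have measure $O(ne^{-\zeta n})$. For the others, $[0,n]$ is covered by intervals $[k-D_k,k+D_k]\subset[-2n,3n]$ with $D_k=D(T^kx)>N$. Select disjoint ones with $\sum D_k\ge n/4$. Their number $l$ is at most $5n/(2N)$.

Fix such a family of intervals. Evolve the standard family $m$, and at each centre $k$ restrict it to the arcs covering $\{\rho\le Ce^{-\zeta D_k}\}$. Restriction multiplies $\cZ$ by at most $C$ and leaves mass at most $Ce^{-\zeta D_k}\cZ$. By (B3), after $D_k$ further steps $\cZ$ has been multiplied by at most $Ce^{-\zeta D_k}$. It grows by at most a constant factor before the next centre. So the family of intervals has probability at most $C^{l+1}e^{-\zeta n/4}$. Finally, $\sum_{l\le5n/(2N)}\binom{5n+1}{2l}C^l\le Ce^{\zeta n/8}$ for large $N$.
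\end{proof}

\paragraph{The tower.}
Divide $\Lambda$ into finitely many sets $Y_i$ according to the labels on $[-N,N]$. Let $x,y\in Y_i$. They are within $C\theta^N$ of each other. By the tempered Hadamard--Perron theorem, their local invariant manifolds have size at least $e^{-C\zeta N}$, which is much larger. So the unstable manifold of $x$ meets the stable manifold of $y$ at a point $z$. For $k\ge0$, the distances from $T^{-k}z$ to $T^{-k}x$ and from $T^kz$ to $T^ky$ are $O(\theta^{N+k})$. Hence $z$ has the labels of $x$ on $(-\infty,N]$ and those of $y$ on $[-N,\infty)$.

It follows that $z$ has the depths of $x$ at times $k\le0$ and those of $y$ at times $k\ge0$. Thus $z\in Y_i$. Moreover, for $j\ge0$ we have $T^jz\in\Lambda$ exactly when $T^jy\in\Lambda$, because the conditions on depths at negative times hold automatically. The same applies to $x$ for $j\le0$.

Therefore the first return map to $Y_i$ is coded by a full shift, whose letters are the label words between successive returns. Finite concatenations are realised by repeating the construction of $z$. Infinite ones are realised by taking limits, using Lemma~\ref{lem:cyl} and the lower bounds on $\rho$. For $W^u(\eta)$ and $W^s(\xi)$ take the smallest arcs of local manifolds containing all points of $Y_i$ with the given past or future.

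The $k$th contracting iterates of these arcs have length $O(\theta^{N+k})$. The derivative bounds for $T$ and $\tau$ along them are $O(e^{C\zeta(N+k)})$. For small $\zeta$, the usual distortion and absolute continuity estimates~\cite{C01} therefore apply with uniform constants. They give the distortion bounds in (H3) and (C), and the regularity of the induced roof in (G2). If $m(Y_i)>0$, the quotient along stable arcs is a full branch Gibbs--Markov map, and $m|_{Y_i}$ projects to its absolutely continuous invariant measure~\cite[Section~3]{Y98}. This gives (G1), and $\nu[\beta]\asymp\lambda_\beta$.

Choose $Y=Y_i$ with $m(Y)\ge c$, and let $R$ be its first return time. We check that $R$ has an exponential moment; here the constants may depend on the force. For $x\in\Lambda$, let $t(x)$ be the first time at least $L$ at which the orbit is in $\Lambda$. Let $E\subset\Lambda$ be the event that $Y$ is avoided at times $1,\dots,t(x)$. By ergodicity and Lemma~\ref{lem:gap}, we can make $\int_Ee^{at}dm$ as small as we wish, with $\int_\Lambda e^{at}dm$ finite, by taking $L$ large and then $a>0$ small.

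On each $Y_i$, the conditional law of the future given the past has bounded density with respect to its marginal. Let $t_1<t_2<\cdots$ be the times obtained by repeating the rule $t$. Successive conditioning gives $\int_Ye^{at_{k+1}}1_{\{R>t_k\}}dm\le C2^{-k}$. Summing over $k$ shows that $\int_Ye^{aR}dm<\infty$.

By (B2), the product of the factors $1/\cos\vartheta$ during a return is at most $C^R/\lambda_\beta$. So (H2) holds with
\[
\ell(\beta)=C\{R(\beta)+|\log\lambda_\beta|\}.
\]
There are at most $C^n$ letters with $R=n$. Hence, for small $s>0$,
\[
\sum_\beta\nu[\beta]^{1-s}\le\sum_nC^{sn}\nu(R=n)^{1-s}<\infty.
\]
Thus $\ell$ has an exponential moment. Also $\mu_w/\lambda_w\asymp e^{O(\eps_0R(w))}$ and $\lambda_w\le C\theta^{R(w)}$, where $R(w)$ is the total return time. So (C) holds for small $\eps_0$.

We next choose $\beta_0,\beta_1$ of uniformly bounded size. By (B2) and (B3), each cylinder of $k$ letters has $\nu$-measure at most $C\theta^k$. Fix $k$ so that this is less than $\frac12$. By Kac's formula, $\nu(R>n)\le C/n$. So for some fixed $n$, with probability greater than $\frac12$ all of $k$ successive letters have $R\le n$. There are therefore two distinct letters with $R\le n$. Their sizes are bounded because $\rho\ge e^{-\zeta(N+n)}$ during their returns.

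The two periodic label sequences differ within a bounded time in each direction, and the orbits concerned stay a definite distance from $\cS$. This gives the separation in (H1). Rotate the coordinates by $\pi/4$ and pass to a fixed power of the return map. Then (G1), (G2), (H1)--(H3) and (C) hold, and $C_0$, $\theta$ and the bounds on $\ell(\beta_0),\ell(\beta_1)$ are independent of the force.

\paragraph{Nondegeneracy.}
Take $w=\beta_0^{2n}$. The four points $\pi\sigma^n(\eta_i.w\xi_j)$, $i,j\in\{0,1\}$, are the corners of a quadrilateral $\Pi$ with stable and unstable sides. The sides are uniformly transverse and have lengths at least $c\lambda_w^{(1+\delta)/2}$. So $\Pi$ contains a sector of definite angle and comparable radius at a corner. Since $\cos\vartheta$ is bounded below there,
\begin{equation}\label{eq:area}
\operatorname{area}\Pi:=\int_\Pi\cos\vartheta\,dr\,d\vartheta\ge c\lambda_w^{1+\delta}.
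\end{equation}

Put $\Omega=\sin\vartheta\,dr$. For the unforced billiard, with the appropriate orientation, the first variation of length gives $d\tau=T^*\Omega-\Omega$. The backward iterates of the unstable sides of $\Pi$ and the forward iterates of its stable sides use only $\beta_0$ and $\beta_1$. So they stay a uniform distance from $\cS$. Along them, $T$ and $\tau$ are $C^1$-close to the corresponding unforced branches, and
\[
d\tau=T^*\Omega-\Omega+o(1)\qquad\text{as }\eps_0\to0.
\]
These iterates have bounded total length. Integrating along them and telescoping gives
\begin{equation}\label{eq:stokes}
|\Delta_w(\eta_1,\xi_1)|=\Big|\int_{\partial\Pi}\Omega\Big|+o(1)=\operatorname{area}\Pi+o(1).
\end{equation}

Alternative (a) would give $|\Delta_w(\eta_1,\xi_1)|\le Cn^a\lambda_w^{6/5}$, with $C,a$ independent of the force. By~\eqref{eq:area}, we can fix $n$, also independent of the force, so that this is at most $\frac12\operatorname{area}\Pi$. For this $n$ the area has a uniform positive lower bound. This contradicts~\eqref{eq:stokes} when $\eps_0$ is small.

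Corollary~\ref{cor:decay} therefore applies. If two sequences agree on $[-n,n]$, then during the zeroth return their collision points and collision times differ by $O(\theta^n)$. Summing over at most $\ell(z_0)$ flights shows that $C^\alpha$ functions on $Q\times S^1$ lift to admissible observables. This proves Theorem~\ref{thm:A}.\qed

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

Benedicks and Young~\cite{BY00} show that the SRB measure of $T$ is modelled by a set with hyperbolic product structure that satisfies axioms (P1)--(P5) of~\cite{Y98}, with exponential tails for the return time $R$. Tangent vectors to its stable curves contract at an exponential rate that tends to zero with $b$; see also~\cite[Section~2]{BV01}.

Make a linear change of coordinates and pass to a power of the return map. Choose $\beta_0,\beta_1$ with distinct fixed points. Then Young's axioms give (G1), (H1), (H3) and the regularity of the roof in (G2). Since $T$ is a smooth diffeomorphism, (H2) and the rest of (G2) hold with $\ell=CR$. We have $\lambda_w\ge c5^{-R(w)}$, so (D) holds with $\kappa=\frac15$ for small $b$. H\"older observables lift to admissible ones, as in Section~\ref{sec:A}.

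For positive $\tau$, Lemma~\ref{lem:limit} shows that
\[
\mathcal L(\tau)=\lim_{n\to\infty}\Delta_{\beta_0^n}(\eta_1,\xi_1)/\hl_{\beta_0^n}
\]
exists. Each term is a continuous linear functional of $\tau$, and the positive functions span $C^3(D)$. By the Banach--Steinhaus theorem, $\mathcal L$ is a continuous linear functional on $C^3(D)$. If $\mathcal L(\tau)\ne0$, then alternative (a) fails, and Corollary~\ref{cor:decay} gives exponential mixing.

It remains to show that $\mathcal L\ne0$. The point $z=\pi(\eta_1.\xi_0)$ is not periodic, and its $T$-orbit accumulates only on the orbits of the two chosen fixed points. Take $\tau$ supported in a small ball about $z$ whose closure misses these periodic orbits and the rest of the orbit of $z$. Choose it with nonzero derivative along $W^u(\eta_1)$ at $z$.

Let $w=\beta_0^n$ with $n$ large. The terms of $\Delta_w(\eta_1,\xi_1)$ before the middle of $w$ sum to $\tau(\pi(\eta_1.w\xi_1))-\tau(z)$, whose modulus is $\asymp\lambda_w$. After the middle, only the two orbits with future $\xi_1$ can visit the ball, and only within a bounded time of the end of $w$. They are then $O(\lambda_w^{1+2\kappa})$ apart, and they contribute with opposite signs. Hence $\mathcal L(\tau)\ne0$.\qed

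\begin{thebibliography}{99}

\bibitem{AD01} J. Aaronson and M. Denker. Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps. \emph{Stoch. Dyn.} \textbf{1} (2001).

\bibitem{AM16} V. Ara\'ujo and I. Melbourne. Exponential decay of correlations for nonuniformly hyperbolic flows with a $C^{1+\alpha}$ stable foliation, including the classical Lorenz attractor. \emph{Ann. Henri Poincar\'e} \textbf{17} (2016).

\bibitem{AGY06} A. Avila, S. Gou\"ezel and J.-C. Yoccoz. Exponential mixing for the Teichm\"uller flow. \emph{Publ. Math. IH\'ES} \textbf{104} (2006).

\bibitem{BDL18} V. Baladi, M. F. Demers and C. Liverani. Exponential decay of correlations for finite horizon Sinai billiard flows. \emph{Invent. Math.} \textbf{211} (2018).

\bibitem{BV05} V. Baladi and B. Vall\'ee. Exponential decay of correlations for surface semi-flows without finite Markov partitions. \emph{Proc. Amer. Math. Soc.} \textbf{133} (2005).

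\bibitem{BC91} M. Benedicks and L. Carleson. The dynamics of the H\'enon map. \emph{Ann. of Math.} \textbf{133} (1991).

\bibitem{BV01} M. Benedicks and M. Viana. Solution of the basin problem for H\'enon-like attractors. \emph{Invent. Math.} \textbf{143} (2001).

\bibitem{BY00} M. Benedicks and L.-S. Young. Markov extensions and decay of correlations for certain H\'enon maps. \emph{Ast\'erisque} \textbf{261} (2000).

\bibitem{BCS25} J. Buzzi, S. Crovisier and O. Sarig. Strong positive recurrence and exponential mixing for diffeomorphisms. Preprint, 2025.

\bibitem{C01} N. Chernov. Sinai billiards under small external forces. \emph{Ann. Henri Poincar\'e} \textbf{2} (2001).

\bibitem{C08} N. Chernov. Sinai billiards under small external forces II. \emph{Ann. Henri Poincar\'e} \textbf{9} (2008).

\bibitem{CELS93} N. Chernov, G. Eyink, J. Lebowitz and Ya. Sinai. Steady-state electrical conduction in the periodic Lorentz gas. \emph{Comm. Math. Phys.} \textbf{154} (1993).

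\bibitem{CM06} N. Chernov and R. Markarian. \emph{Chaotic Billiards}. Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem{Cl18} V. Climenhaga. Specification and towers in shift spaces. \emph{Comm. Math. Phys.} \textbf{364} (2018).

\bibitem{DL26} M. F. Demers and C. Liverani. Recent progress in the application of transfer operators to dispersing billiards. arXiv:2606.10155.

\bibitem{D98} D. Dolgopyat. On decay of correlations in Anosov flows. \emph{Ann. of Math.} \textbf{147} (1998).

\bibitem{KS86} A. Katok and J.-M. Strelcyn. \emph{Invariant Manifolds, Entropy and Billiards; Smooth Maps with Singularities}. Lecture Notes in Math. 1222, Springer, 1986.

\bibitem{Le25} G. Leclerc. Fourier decay of equilibrium states and the Fibonacci Hamiltonian. Preprint, 2025.

\bibitem{L04} C. Liverani. On contact Anosov flows. \emph{Ann. of Math.} \textbf{159} (2004).

\bibitem{M07} I. Melbourne. Rapid decay of correlations for nonuniformly hyperbolic flows. \emph{Trans. Amer. Math. Soc.} \textbf{359} (2007).

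\bibitem{M18} I. Melbourne. Superpolynomial and polynomial mixing for semiflows and flows. \emph{Nonlinearity} \textbf{31} (2018).

\bibitem{MV23} I. Melbourne and P. Varandas. Good inducing schemes for uniformly hyperbolic flows, and applications to exponential decay of correlations. arXiv preprint, 2023.

\bibitem{T18} M. Tsujii. Exponential mixing for generic volume-preserving Anosov flows in dimension three. \emph{J. Math. Soc. Japan} \textbf{70} (2018).

\bibitem{TZ23} M. Tsujii and Z. Zhang. Smooth mixing Anosov flows in dimension three are exponentially mixing. \emph{Ann. of Math.} \textbf{197} (2023).

\bibitem{Y98} L.-S. Young. Statistical properties of dynamical systems with some hyperbolicity. \emph{Ann. of Math.} \textbf{147} (1998).

\end{thebibliography}

\end{document}
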